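# Wolff potentials and trace inequalities on products of trees for all exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the measures $\mu$ for which the Hardy operator on a product of $d$ trees, with a product weight $w$, maps $L^p(w)$ into $L^q(\mu)$. The result holds for all $d$, all $1<p<\infty$ and all $0<q<\infty$. For $q=p$ the criterion is the single box condition; for $p\ne2$ this was open already for two trees. For $q<p$ the criterion is integrability of a Wolff potential. We also prove the strong capacitary inequality and the surrogate maximum principle for all $d$ and $p$, and we deduce trace theorems for multi-parameter Riesz potentials.

## 1. Introduction

A *forest* is a finite partially ordered set in which the ancestors $\{R:R\ge x\}$ of each element $x$ form a chain. Let $T=T_1\times\dots\times T_d$ be a product of forests with the coordinatewise order. The model is a family of dyadic rectangles ordered by inclusion. Fix $1<p<\infty$, put $p'=p/(p-1)$, and fix a product weight $w(R)=\prod_iw_i(R_i)$ with $w_i>0$.

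A *measure* is a function $\mu:T\to[0,\infty)$. It is not assumed to be a product. We write $|\mu|$ for its total mass and $\mu^*(R)=\sum_{x\le R}\mu(x)$. The Hardy operator, the Wolff potential and the energy are
$$
Jf(x)=\sum_{R\ge x}w(R)f(R),\qquad W\mu=J\big((\mu^*)^{p'-1}\big),\qquad \mathcal E(\mu)=\sum_Rw(R)\mu^*(R)^{p'}=\int W\mu\,d\mu .
$$
Write $\|f\|=\|f\|_{L^p(w)}$, and let $N_q(\mu)$ be the best constant in the trace inequality
$$\|Jf\|_{L^q(\mu)}\le N_q(\mu)\,\|f\|.$$
With the convention $0/0=0$, put
$$
\operatorname{Box}(\mu)=\max_R\frac1{\mu^*(R)}\sum_{Q\le R}w(Q)\mu^*(Q)^{p'},\qquad K(R)=\sum_{Q\ge R}w(Q),
$$
$$
\operatorname{Cap}(E)=\inf\{\|f\|^p: f\ge0,\ Jf\ge1\text{ on }E\}.
$$
The constants $C$, and those implicit in $\lesssim$ and $\approx$, never depend on the forests, the weights or the measures.

### Previous results

For $d=1$ the theory is classical. See [AH] for the strong capacitary inequality and the case $q>p$, and [KS, ARS] for $q=p$. Wolff potential criteria for $q<p$ are due to Cascante, Ortega and Verbitsky [COV1, COV2] and, for general positive dyadic operators with $q>1$, to Tanaka [Ta].

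For $d\ge2$ both the maximum principle and the maximal theorem fail for general $\mu$. Products of half-lines, where there is no branching, are treated in [Sa, KMP]. For general trees the known results concern $p=q=2$.

* Arcozzi, Mozolyako, Perfekt and Sarfatti [AMPS] proved the strong capacitary inequality for $d=2$ and $w\equiv1$.
* The equivalence $N_2^2\approx\operatorname{Box}$ was proved for $d=2$ in [AMPVZ] and for $d=3$ in [MPVZ1]. Paparizos and Psaromiligkos [PP] recently proved it for all $d$, with the sharp constant $4^d$, and derived a capacitary criterion. Their proof uses traces of powers of operators on Hilbert space.
* The surrogate maximum principle (Theorem 2(c) below) was known for $d=2$ with every $\tau$ [MPVZ2] and for $d=3$ with $\tau=2/3$ [MPVZ1]. Mozolyako and Volberg [MV] record that no $\tau<1$ was known for $d=4$.

The extension to $p\ne2$ was proposed in [AMPS]. Mozolyako, Psaromiligkos and Volberg [MPV] list it as open already for $d=2$. They show by counterexamples that the lemmas used for $p=2$ break down both for $p<2$ and for $p>2$.

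### Results

**Theorem 1.** Let $d\ge1$ and $1<p<\infty$. For every measure $\mu$:

(a) If $0<q<p$ and $1/q=1/r+1/p$, then $N_q(\mu)\approx\|(W\mu)^{1/p'}\|_{L^r(\mu)}$.

(b) $N_p(\mu)\approx\operatorname{Box}(\mu)^{1/p'}$.

(c) If $p<q<\infty$, then $N_q(\mu)\approx\max_R\mu^*(R)^{1/q}K(R)^{1/p'}$.

**Theorem 2.** Let $d\ge1$ and $1<p<\infty$.

(a) *Carleson embedding in every $L^s$.* For $1<s<\infty$ and $\varphi\ge0$, with $\langle\varphi\rangle_R=(\varphi\mu)^*(R)/\mu^*(R)$,
$$\sum_Rw(R)\mu^*(R)^{p'}\langle\varphi\rangle_R^s\lesssim\operatorname{Box}(\mu)\int\varphi^s\,d\mu .$$

(b) *Strong capacitary inequality.* For $f\ge0$,
$$\int_0^\infty\operatorname{Cap}(\{Jf>t\})\,t^{p-1}\,dt\lesssim\|f\|^p .$$

(c) *Surrogate maximum principle.* For $0<\tau<1$ and $\delta>0$,
$$\sum_{R:\,W\mu(R)\le\delta}w(R)\mu^*(R)^{p'}\le C_{p,d,\tau}\,\delta^{1-\tau}\int(W\mu)^\tau d\mu\le C_{p,d,\tau}\,(\delta|\mu|)^{1-\tau}\mathcal E(\mu)^\tau .$$

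On $\mathbb R^{n_1}\times\dots\times\mathbb R^{n_d}$, with $0<\alpha_i<n_i/p$, define the product Riesz potential and its Wolff potential by
$$
\mathcal Jf(x)=\int\frac{f(y)\,dy}{\prod_i|x_i-y_i|^{n_i-\alpha_i}},\qquad
\mathcal W\mu(x)=\int_{(0,\infty)^d}\bigg(\frac{\mu\big(\prod_iB(x_i,t_i)\big)}{\prod_it_i^{n_i-\alpha_ip}}\bigg)^{p'-1}\prod_i\frac{dt_i}{t_i}.
$$
The potential $\mathcal J\rho$ of a measure $\rho$ is defined in the same way.

**Theorem 3.** Let $\mu$ be a locally finite Borel measure, and let $\mathcal N_q(\mu)$ be the norm of $\mathcal J:L^p(dx)\to L^q(\mu)$. Let $R$ run over products of dyadic cubes $R_i$ of side $\ell(R_i)$, and let $r$ be as in Theorem 1. Then, with constants depending also on the $n_i$ and $\alpha_i$,
$$
\mathcal N_q(\mu)\approx
\begin{cases}
\|(\mathcal W\mu)^{1/p'}\|_{L^r(\mu)},&0<q<p,\\[3pt]
\sup_R\Big(\frac1{\mu(R)}\int_R\mathcal J(1_R\mu)^{p'}dx\Big)^{1/p'},&q=p,\\[3pt]
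\sup_R\mu(R)^{1/q}\prod_i\ell(R_i)^{\alpha_i-n_i/p},&p<q<\infty .
\end{cases}
$$
Theorem 2(b) also holds for $\mathcal J$ and the capacity it defines on $L^p(dx)$.

**What is new.** Theorems 1(b) and 2(b) settle the problem for $p\ne2$ in every dimension $d\ge2$. Theorem 2(c) answers the question left open in [MV]. To my knowledge, Theorems 1(a), 2(a) and 2(c) are new in this generality even for $p=2$. The case $q>p$ is much easier and is included for completeness; for Euclidean results of that type see [KMP]. We do not obtain sharp constants.

### Method

Theorem 1(a) resembles the Wolff potential criterion of [Ta]. That paper's basic tool [Ta, Lemma 2.1], which comes from [COV1], expands a power of a dyadic sum into a sum over nested cubes. Rectangles containing a point need not be nested. However, by the Erdős–Szekeres theorem, a fixed proportion of the $k$-th power comes from $k$-tuples that increase in one group of coordinates and decrease in the others. We estimate consecutive members of such a tuple by induction on $d$. The resulting inequality, Theorem 6, replaces the maximal theorem and the stopping cubes of [Ta].

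Splitting the coordinates of a pair of rectangles into two groups is also used in [MPVZ1, PP]. We organize the estimates through the standard duality between norm inequalities and entropy inequalities, as in [CC]. The auxiliary measure in §4.1 is in the spirit of Maz'ya and Verbitsky [MaV].

## 2. Entropy preliminaries

Put $\beta=p-1$, so that $p'-1=1/\beta$. Call $\mu$ *admissible* if $N_p(\mu)\le1$. The admissible measures form a convex set. The following is the usual Schur test.

**Lemma 4.** For every measure $\rho$, the measure $\rho/(W\rho)^\beta$ is admissible.

*Proof.* Let $f\ge0$. On the support of $\rho$, Hölder's inequality gives $(Jf)^p\le(W\rho)^\beta J(f^p/\rho^*)$. Divide by $(W\rho)^\beta$, integrate against $\rho$ and change the order of summation. ∎

All random variables take finitely many values. We write $\pi_Y$ for the law of $Y$, $H$ for Shannon entropy, and $I(Y;Z)=H(Y)-H(Y|Z)$ for mutual information. We freely use the chain rule, data processing, and the fact that conditioning does not increase entropy. For a random vertex $Y\in T$ and any random variable $Z$, put
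$$
D(Y\|\mu)=-H(Y)-\mathbb E\log\mu(Y),\qquad h(Y|Z)=H(Y|Z)+\mathbb E\log w(Y).
$$

Jensen's inequality gives Gibbs' inequality: for $u\ge0$,
$$H(Y)+\mathbb E\log u(Y)\le\log\sum_yu(y),\tag{1}$$
with equality when $\pi_Y$ is proportional to $u$. We use three special cases, the last two obtained by conditioning. For $f,g\ge0$ and random vertices $X\le R$,
$$\mathbb E\log g(X)-D(X\|\mu)\le\log\int g\,d\mu,\tag{2}$$
$$h(R|X)+\mathbb E\log f(R)\le\mathbb E\log Jf(X),\tag{3}$$
$$-I(X;R)-D(X\|\mu)\le\mathbb E\log\mu^*(R).\tag{4}$$
Equality holds in (2) if $\pi_X\propto g\mu$. It holds in (3) if, given $X$, the law of $R$ is proportional to $wf$ on the ancestors of $X$. It holds in (4) if, given $R$, the law of $X$ is proportional to $\mu$ on $\{x\le R\}$.

For $X\le R$ define
$$
\begin{aligned}
e(X,R)&=\beta\,h(R|X)-I(X;R)\\
&=p\,h(R|X)+D(R\|w)\\
&=pH(R|X)-H(R)+\beta\,\mathbb E\log w(R).
\end{aligned}\tag{5}
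$$
Let $\kappa(X)$ be the maximum of $e(X,R)$ over all joint laws with $X\le R$ and the given law of $X$. It plays the role of minus the logarithm of a capacity. All maxima below exist by compactness.

**Lemma 5.**

(i) $\kappa(X)=\max\{p\,\mathbb E\log Jf(X):f\ge0,\ \|f\|=1\}$. In particular, $\kappa(R)\le\kappa(X)$ if $X\le R$.

(ii) For $\mu\ne0$ and $0<q<\infty$, we have $q\log N_q(\mu)=\max_X\big[\frac qp\kappa(X)-D(X\|\mu)\big]$.

(iii) $\kappa(X)=\min\{D(X\|\mu):\mu\text{ admissible}\}$.

*Proof.* (i) By (2), $D(R\|w)=\max_{\|f\|=1}p\,\mathbb E\log f(R)$. Insert this in the second line of (5), maximize over $R$ first, and use (3). The last assertion holds because $Jf(R)\le Jf(X)$.

(ii) By (2), $q\log N_q(\mu)=\max_{\|f\|=1}\max_X[q\,\mathbb E\log Jf(X)-D(X\|\mu)]$. Exchange the maxima and use (i).

(iii) Part (ii) gives $\kappa(X)\le D(X\|\mu)$ for admissible $\mu$. Conversely, let $f$ be a maximizer in (i) and put $\rho=\pi_X/Jf$. The derivative of $p\,\mathbb E\log Jf(X)-\log\|f\|^p$ with respect to $f(R)$ is
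$$p\,w(R)\big(\rho^*(R)-f(R)^{\beta}\big).$$
It vanishes if $f(R)>0$ and is nonpositive if $f(R)=0$. In both cases $\rho^*(R)=f(R)^\beta$, so $W\rho=Jf$. By Lemma 4, $\mu=\pi_X/(Jf)^p$ is admissible, and $D(X\|\mu)=\kappa(X)$. ∎

## 3. The main inequality

For a measure $\mu$ put
$$L_\mu g(x)=J\big((\mu/w)^{1/p}g\big)(x)=\sum_{R\ge x}w(R)^{1/p'}\mu(R)^{1/p}g(R).$$
If $\mu$ is admissible, then $L_\mu$ has norm at most $1$ on $L^p(\mu)$.

**Theorem 6.**

(i) If $\mu$ is admissible and $p\le s<\infty$, then $\|L_\mu\|_{L^s(\mu)\to L^s(\mu)}\le C_{p,d,s}$.

(ii) If $X\le R$ and $0<\varepsilon<1$, then
$$e(X,R)\le(1-\varepsilon)\kappa(R)+\varepsilon\kappa(X)+C_{p,d,\varepsilon}.\tag{6}$$

*Proof.* We argue by induction on $d$, assuming (ii) for products of fewer than $d$ forests. For $d=1$ nothing is assumed.

Let $A\subsetneq\{1,\dots,d\}$, possibly empty, and let $B$ be its complement. Write $R=(R_A,R_B)$ and $w=w_Aw_B$. Put $h(R_A|Z)=H(R_A|Z)+\mathbb E\log w_A(R_A)$, and likewise for $B$. Write $Y\le_AQ$ if $Y_A\le Q_A$ and $Y_B=Q_B$. For such pairs define
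$$e_A(Y,Q)=\beta\,h(Q_A|Y)-I(Y;Q),\qquad\kappa_A(Y)=\max_{Q:\,Y\le_AQ}e_A(Y,Q).$$
We claim that for $0<\eta<1$,
$$e_A(Y,Q)\le(1-\eta)\kappa_A(Q)+\eta\kappa_A(Y)+C_{p,d,\eta}.\tag{7}$$

If $A=\emptyset$, then $Q=Y$ and $e_A=\kappa_A=-H(Y)$, so (7) is trivial. Otherwise pick $i\in A$ and regard $T_i\times T_B$ as a disjoint union of copies of $T_i$. This makes $(T,\le_A,w_A)$ a weighted product of $|A|<d$ forests, whose functionals $e,\kappa$ are $e_A,\kappa_A$. So (7) is the induction hypothesis.

**Step 1: comparing $\kappa_A$ with $\kappa$.** If $Y\le Q$, then
$$\kappa_A(Q)\le\kappa(Y)-pH(Q_B|Y)-\beta\,\mathbb E\log w_B(Q_B).\tag{8}$$

To see this, let $Z$ attain $\kappa_A(Q)$, and take it conditionally independent of $Y$ given $Q$. Then $Y\le Z$ and $Z_B=Q_B$. Also
$$H(Z|Y)=H(Q_B|Y)+H(Z_A|Y,Q_B)\ge H(Q_B|Y)+H(Z_A|Q).$$
The last line of (5) now gives
$$\kappa(Y)\ge e(Y,Z)\ge e_A(Q,Z)+pH(Q_B|Y)+\beta\,\mathbb E\log w_B(Q_B),$$
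which is (8).

**Step 2: a crossing pair.** Let $0<\eta\le1/p'$. Suppose that $X\le R$, $X\le R'$, $R_A\le R'_A$ and $R_B\ge R'_B$. Then
$$\beta\big[h(R'_A|R,X)+h(R_B|R',X)\big]-I(R;R')\le(1-\eta)\kappa(R')+\eta\kappa(X)+C.\tag{9}$$

Put $Q=(R'_A,R_B)$, so that $R\le_AQ$ and $R'\le Q$. Abbreviate
$$a=H(R_B|R'),\qquad b=H(R_B|X),\qquad\omega=\mathbb E\log w_B(R_B).$$
Since $Q$ is a function of $(R',R_B)$, we have $I(R;Q)\le I(R;R')+a$. Apply (7) to the pair $(R,Q)$, and then (8) to the pairs $(R',Q)$ and $(X,R)$:
$$
\begin{aligned}
\beta\,h(R'_A|R)-I(R;R')-a&\le e_A(R,Q)\le(1-\eta)\kappa_A(Q)+\eta\kappa_A(R)+C\\
&\le(1-\eta)\big(\kappa(R')-pa\big)+\eta\big(\kappa(X)-pb\big)-\beta\omega+C .
\end{aligned}
$$
Thus the right side of (9) is at least
$$\beta\,h(R'_A|R)+(\beta-p\eta)a+p\eta\,b+\beta\omega-I(R;R').$$
Here $\beta-p\eta\ge0$, both $a$ and $b$ are at least $H(R_B|R',X)$, and $h(R'_A|R)\ge h(R'_A|R,X)$. This proves (9).

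**Step 3: monotone tuples.** Let $\mu$ be admissible, $G\subset T$ and $\lambda>0$. Put $V=L_\mu1_G$ and $E=\{V\ge\lambda\}$, and assume $\mu(E)>0$. Fix an integer $k\ge p'$ and let $\eta=1/k$. In this step and the next we prove
$$\lambda^{s_k}\mu(E)\le C_{p,d,k}\,\mu(G),\qquad s_k=\frac{kp}{1+\eta(k-1)}>\frac{kp}2.\tag{10}$$

Put $u=w^{1/p'}\mu^{1/p}1_G$ and consider the probability law
$$\mathbb P_0(x,R^1,\dots,R^k)=\frac{\mu(x)1_E(x)}{\mu(E)}\prod_{i=1}^k\frac{u(R^i)1_{R^i\ge x}}{V(x)}.$$
For $A\subset\{2,\dots,d\}$ let $\Omega_A$ be the event
$$R^1_A\le\dots\le R^k_A,\qquad R^1_B\ge\dots\ge R^k_B .$$

There is $n=n(k,d)$ such that any list of $n$ ancestors of a vertex has $k$ entries which, suitably ordered, satisfy some $\Omega_A$. Indeed, sort the list so that the first coordinate is nonincreasing, and apply the Erdős–Szekeres theorem on monotone subsequences to each remaining coordinate in turn. Applying this to $n$ conditionally independent samples and using exchangeability, we get $1\le n^k\sum_A\mathbb P_0(\Omega_A)$.

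Fix $A$ with $\mathbb P_0(\Omega_A)\ge2^{-d}n^{-k}$. From now on $X$ and $\mathbf R=(R^1,\dots,R^k)$ have the joint law $\mathbb P_0(\,\cdot\,|\Omega_A)$. Put
$$D_0=D(X\|\mu),\qquad D_i=D(R^i\|\mu),\qquad\Delta=\sum_{i=1}^kH(R^i|X)-H(\mathbf R|X).$$
These numbers are finite. The relative entropy of the new law with respect to $\mathbb P_0$ is $-\log\mathbb P_0(\Omega_A)\le C$. It also equals
$$\big[D_0+\log\mu(E)\big]+\Delta+\sum_{i=1}^k\big[\mathbb E\log V(X)-\mathbb E\log u(R^i)-H(R^i|X)\big].$$
Each bracket is nonnegative by (1), and $\Delta\ge0$. Hence each of these terms is at most $C$. Using $V(X)\ge\lambda$ and the last line of (5), we obtain
$$D_0\le-\log\mu(E)+C,\qquad\Delta\le C,\qquad e(X,R^i)\ge p\log\lambda+D_i-C.\tag{11}$$
Since $R^i\in G$, (2) also gives
$$D_i\ge-\log\mu(G)\qquad(1\le i\le k).\tag{12}$$

**Step 4: summing along the tuple.** For $i\ne j$, subadditivity of entropy gives $I(R^i;R^j|X)\le\Delta\le C$. So, once $X$ is given, further conditioning on $R^j$ lowers the entropy of any function of $R^i$ by at most $C$. Apply (9) to $(R^i,R^{i+1})$ and use Lemma 5(iii). For $1\le i<k$ this gives
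$$\beta\big[h(R^{i+1}_A|X)+h(R^i_B|X)\big]-I(R^i;R^{i+1})\le(1-\eta)D_{i+1}+\eta D_0+C.\tag{13}$$

The two blocks of coordinates not used in (13) form the vertex $S=(R^1_A,R^k_B)\ge X$. Since $e(X,S)\le\kappa(X)\le D_0$ and $I(X;S)\le I(X;\mathbf R)$,
$$\beta\big[h(R^1_A|X)+h(R^k_B|X)\big]-I(X;\mathbf R)\le D_0+C.\tag{14}$$

From $H(\mathbf R)\le H(R^1)+\sum_{i<k}H(R^{i+1}|R^i)$ we get
$$I(X;\mathbf R)+\sum_{i<k}I(R^i;R^{i+1})\le\sum_{i=1}^kI(X;R^i)+\Delta .$$
Also $h(R^i|X)\le h(R^i_A|X)+h(R^i_B|X)$. Adding (14) and all the inequalities (13) therefore yields
$$\sum_{i=1}^ke(X,R^i)\le D_0+\sum_{i=2}^k\big[(1-\eta)D_i+\eta D_0\big]+C.$$
By (11) and (12),
$$kp\log\lambda\le(D_0-D_1)+\eta\sum_{i=2}^k(D_0-D_i)+C\le\big(1+\eta(k-1)\big)\log\frac{\mu(G)}{\mu(E)}+C.$$
This is (10).

Thus the linear operator $L_\mu$ is bounded on $L^p(\mu)$ and is of restricted weak type $(s_k,s_k)$, where $s_k\to\infty$. The Marcinkiewicz interpolation theorem in its restricted weak type form [Gr, Theorem 1.4.19] gives boundedness on $L^s(\mu)$ for $p<s<s_k$. This proves (i).

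**Step 5: (i) implies (ii).** Let $\mu$ be the average of the minimizing measures for $X$ and for $R$ in Lemma 5(iii). Then $\mu$ is admissible, and
$$D(X\|\mu)\le\kappa(X)+\log2,\qquad D(R\|\mu)\le\kappa(R)+\log2 .$$
Put $s=p/\varepsilon$, $g=(\pi_R/\mu)^{1/s}$ and $f=(\mu/w)^{1/p}g$. Then $\|g\|_{L^s(\mu)}=1$, $Jf=L_\mu g$, and
$$p\,\mathbb E\log f(R)=D(R\|w)-(1-\varepsilon)D(R\|\mu).$$
By (5), (3), (2) and part (i),
$$e(X,R)-(1-\varepsilon)D(R\|\mu)\le p\,\mathbb E\log L_\mu g(X)\le\varepsilon D(X\|\mu)+\varepsilon\log\int(L_\mu g)^sd\mu\le\varepsilon D(X\|\mu)+C.$$
This proves (6) and completes the induction. ∎

## 4. The trace inequalities

We may assume $\mu\ne0$. In each statement both sides scale in the same way under $\mu\mapsto t\mu$, so we may normalize.

### 4.1. Proof of Theorems 1(b) and 2(a)

The dual form of the trace inequality for $q=p$ is $\mathcal E(\varphi\mu)\le N_p(\mu)^{p'}\int\varphi^{p'}d\mu$. Taking $\varphi=1_{\{x\le R\}}$ gives $\operatorname{Box}(\mu)\le N_p(\mu)^{p'}$.

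Conversely, let $\operatorname{Box}(\mu)=1$. Put
$$\nu=w(\mu^*)^{p'},\qquad\sigma=\mu+\nu,\qquad N=N_p(\sigma).$$
Then $\nu^*\le\mu^*$ and $\sigma^*\le2\mu^*$. Since $T$ is finite, $0<N<\infty$. Let $M_s$ be the norm from $L^s(\nu)$ to $L^s(\sigma)$ of the operator
$$Ug=J\big((\mu^*)^{p'-1}g\big)=J\big((\nu/w)^{1/p}g\big).$$
We have three estimates.

* $M_1\le2$, because $\int U|g|\,d\sigma=\sum w(\mu^*)^{p'-1}\sigma^*|g|$.
* $M_p=N$, because the values of $f$ on $\{\nu=0\}=\{\sigma^*=0\}$ do not affect $Jf$ on the support of $\sigma$.
* $M_s\le C_sN$ for $p<s<\infty$. Indeed, $\sigma/N^p$ is admissible, so $L_\sigma$ has norm at most $C_sN$ on $L^s(\sigma)$ by Theorem 6(i). Moreover $Ug=L_\sigma((\nu/\sigma)^{1/p}g)$ and $(\nu/\sigma)^{s/p}\sigma\le\nu$.

The Riesz–Thorin theorem between the exponents $1$ and $2p$ gives $N\le2^{1-\theta}(CN)^\theta$ with $\theta=\theta(p)<1$. Hence $N_p(\mu)\le N\le C$, which proves Theorem 1(b).

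It follows that $M_s\le C_s$ for all $1\le s<\infty$. Since $\int(Ug)\varphi\,d\mu=\sum_R\nu(R)g(R)\langle\varphi\rangle_R$, duality gives Theorem 2(a). ∎

Each vertex lies below exactly one maximal vertex, so $|\nu|\le|\mu|$. Taking $g=1$ and undoing the normalization, we also obtain
$$\int(W\mu)^sd\mu\le C_s\operatorname{Box}(\mu)^s\,|\mu|\qquad(1\le s<\infty).\tag{15}$$

### 4.2. Proof of Theorem 1(a)

Put $\theta=q/p$ and $\gamma=r/p'=\beta\theta/(1-\theta)$. For $f\ge0$, Hölder's inequality and Lemma 4 give
$$\int(Jf)^qd\mu\le\Big(\int\frac{(Jf)^p}{(W\mu)^\beta}\,d\mu\Big)^\theta\Big(\int(W\mu)^\gamma d\mu\Big)^{1-\theta}\le\|f\|^q\Big(\int(W\mu)^\gamma d\mu\Big)^{q/r}.$$

For the converse let $N_q(\mu)=1$. Choose three random vertices as follows.

* $X$ has law proportional to $(W\mu)^\gamma\mu$.
* Given $X$, the vertex $R\ge X$ has law proportional to $w(\mu^*)^{1/\beta}$.
* Given $R$, the vertex $X'\le R$ has law proportional to $\mu$.

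The equality cases of (2), (3) and (4) give
$$\frac{1-\theta}\theta\log\int(W\mu)^\gamma d\mu=\beta\,h(R|X)-I(X';R)-D(X'\|\mu)-\frac{1-\theta}\theta D(X\|\mu).$$
By (5), the first two terms on the right add up to $\frac1{p'}e(X,R)+\frac1pe(X',R)$. By Lemma 5(ii), $D(Y\|\mu)\ge\theta\kappa(Y)$ for every $Y$. So the right side is at most
$$\tfrac1{p'}e(X,R)+\tfrac1pe(X',R)-\big[(1-\theta)\kappa(X)+\theta\kappa(X')\big].$$

Apply (6) to $(X,R)$ with $\varepsilon=1-\theta$, and to $(X',R)$ with $\varepsilon=\theta$. Since $\kappa(R)\le\min(\kappa(X),\kappa(X'))$, both $e(X,R)$ and $e(X',R)$ are at most $(1-\theta)\kappa(X)+\theta\kappa(X')+C$. Hence $\int(W\mu)^\gamma d\mu\le C$. ∎

### 4.3. Proof of Theorem 1(c)

The lower bound follows by testing with $f=1_{\{Q\ge R\}}$.

Conversely, assume $\mu^*\le K^{-q/p'}$. By Lemma 5(ii) it suffices to show that $\frac qp\kappa(X)\le D(X\|\mu)+C$ for every $X$. Let $R$ attain $\kappa(X)$, let $R'$ be a conditionally independent copy of $R$ given $X$, and let $S\ge X$ be their coordinatewise minimum. Then $I(X;S)\le2I(X;R)$.

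Put $\varepsilon=\min(1,q/p-1)$ and
$$\Lambda=(1-\varepsilon)\mathbb E\log K(R)+\varepsilon\,\mathbb E\log K(S).$$
Averaging (4) for $R$ and for $S$ with weights $1-\varepsilon$ and $\varepsilon$ gives
$$D(X\|\mu)\ge\frac qp\big[\beta\Lambda-I(X;R)\big].$$
It remains to show that $h(R|X)\le\Lambda+C$.

Write $K(R)=\prod_iK_i(R_i)$ with $K_i(R_i)=\sum_{Q_i\ge R_i}w_i(Q_i)$. Then $K_i(S_i)=\max(K_i(R_i),K_i(R_i'))$. Put
$$\psi(t,t')=\frac1t\min\Big(\frac t{t'},\frac{t'}t\Big)^{\varepsilon/2},\qquad\Psi(R,R')=\prod_i\psi\big(K_i(R_i),K_i(R'_i)\big).$$
The function $\psi$ decreases in $t$, and $\int_0^\infty\psi\,dt=4/\varepsilon$. As $R_i$ runs over the ancestors of $x_i$, the intervals $(K_i(R_i)-w_i(R_i),K_i(R_i)]$ are disjoint. Therefore $\sum_{R\ge x}w(R)\Psi(R,R')\le(4/\varepsilon)^d$.

Now apply (1) conditionally on $(X,R')$:
$$h(R|X)=h(R|X,R')\le C-\mathbb E\log\Psi(R,R')=C+\Lambda .$$
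The last equality holds because $R$ and $R'$ have the same law. ∎

## 5. Potential theory

### 5.1. Proof of Theorem 2(b)

**Lemma 7.** For any finite family of admissible measures $\mu_k$ indexed by integers,
$$\mathcal E\Big(\sum_k2^{k\beta}\mu_k\Big)\lesssim\sum_k2^{kp}|\mu_k|.$$

*Proof.* Put $u_k=2^{k\beta}\mu_k^*$ and $a_k=2^{kp}|\mu_k|$. For $j\le k$, the measure $\sigma=\mu_j+\mu_k$ satisfies $\operatorname{Box}(\sigma)\le C$ and $|\sigma|\le2^{-jp}(a_j+a_k)$. By Hölder's inequality and (15) for $\sigma$ with $s=2p$,
$$\sum_Rw\,u_j^{p'-1}u_k=2^{j+k\beta}\int W\mu_j\,d\mu_k\lesssim2^{j+k\beta}|\mu_k|^{1-\frac1{2p}}|\sigma|^{\frac1{2p}}\le2^{-(k-j)/2}(a_j+a_k).$$

At a given vertex, let $m$ be an index for which $u_m$ is largest. Hölder's inequality gives
$$\Big(\sum_ku_k\Big)^{p'}\lesssim\sum_k(1+|k-m|)^{p'}\min(u_k,u_m)^{p'}\le\sum_{j\le k}(1+k-j)^{p'}u_j^{p'-1}u_k .$$
Sum against $w$ and use the previous estimate. ∎

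For $E\subset T$, minimize $\|g\|^p/p$ subject to the linear constraints $Jg\ge1$ on $E$. The minimizer $g$ is nonnegative. The Lagrange multipliers form a measure $\mu_E$ on $E$ with $\mu_E^*=g^\beta$ and $Jg=1$ on its support. Thus $W\mu_E=1$ on the support of $\mu_E$, so $\mu_E$ is admissible by Lemma 4. Also
$$|\mu_E|=\int Jg\,d\mu_E=\|g\|^p=\operatorname{Cap}(E).$$

Let $\mu_k$ be this measure for $E_k=\{Jf>2^k\}$. Put $\rho=\sum_{|k|\le n}2^{k\beta}\mu_k$ and $\Sigma=\sum_{|k|\le n}2^{kp}\operatorname{Cap}(E_k)$. By Lemma 7,
$$\Sigma\le\int Jf\,d\rho\le\|f\|\,\mathcal E(\rho)^{1/p'}\lesssim\|f\|\,\Sigma^{1/p'}.\tag{16}$$
Hence $\Sigma\lesssim\|f\|^p$. Let $n\to\infty$. ∎

### 5.2. Proof of Theorem 2(c)

The second inequality is Hölder's. For the first, put
$$a=w(\mu^*)^{p'-1}1_{\{W\mu\le\delta\}},\qquad V(x)=\sum_{R\ge x}a(R),\qquad\mathcal E_\delta=\sum_Ra(R)\mu^*(R).$$
We must bound $\mathcal E_\delta$, and may assume it is positive. Let $(X,R)$ have the law $\mu(x)a(R)1_{x\le R}/\mathcal E_\delta$, and put $v=\mathbb E\log V(X)$. Then $\pi_X=V\mu/\mathcal E_\delta$ and $\pi_R=a\mu^*/\mathcal E_\delta$. Consequently
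$$h(R|X)=v-(p'-1)\mathbb E\log\mu^*(R),\qquad D(R\|w)=p'\,\mathbb E\log\mu^*(R)-\log\mathcal E_\delta ,$$
and so $e(X,R)=pv-\log\mathcal E_\delta$.

By Lemmas 4 and 5(iii),
$$\kappa(X)\le D\big(X\,\|\,\mu/(W\mu)^\beta\big)=v-\log\mathcal E_\delta+\beta\,\mathbb E\log W\mu(X).$$

To bound $\kappa(R)$, define $\rho(R)=a(R)\sum_{x\le R}\mu(x)/V(x)$ where $a(R)>0$, and $\rho(R)=0$ elsewhere. Changing the order of summation gives $\rho^*\le\mu^*$. Hence $W\rho\le\delta$ on the support of $\rho$, and $\delta^{-\beta}\rho$ is admissible by Lemma 4. Moreover $\rho(R)=\mathcal E_\delta\,\pi_R(R)\,\mathbb E[1/V(X)\,|\,R]$. By Jensen's inequality,
$$\kappa(R)\le D(R\,\|\,\delta^{-\beta}\rho)\le v-\log\mathcal E_\delta+\beta\log\delta .$$

Insert the value of $e(X,R)$ and these two bounds in (6) with $\varepsilon=\tau$, and divide by $\beta$. Using Jensen's inequality once more,
$$-C\le\mathbb E\log\frac{\delta^{1-\tau}W\mu(X)^\tau}{V(X)}\le\log\Big(\frac{\delta^{1-\tau}}{\mathcal E_\delta}\int(W\mu)^\tau d\mu\Big).\qquad∎$$

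## 6. Product Riesz potentials: proof of Theorem 3

**Passage to dyadic grids.** Let $\mathcal D=\mathcal D_1\times\dots\times\mathcal D_d$ be a product of dyadic grids, and put
$$w(R)=\prod_i\ell(R_i)^{(\alpha_ip-n_i)(p'-1)}.$$
Define $Jf=\sum_{R\in\mathcal D}w(R)f(R)1_R$. Define $W,\mathcal E,\operatorname{Box},K,N_q$ as before, with the measure $\mu(R)$ of the rectangle in place of $\mu^*(R)$.

Theorem 1 and Lemma 7 remain true in this setting. To see this, exhaust each $\mathcal D_i$ by finite subfamilies, which are forests. Restrict $\mu$ to the union of the retained rectangles, and push it forward by the map sending a point to the smallest retained rectangle containing it. For the resulting measure, the quantities of §1 are the truncations of those just defined. They increase to the untruncated quantities by monotone convergence.

**Reduction to $J$.** Wolff's inequality ([HW]; see also [AH, §4.5] and [COV1]) states that for a finite measure $\rho$ on $\mathbb R^m$ and $0<\alpha<m/p$,
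$$\int\Big(\int\frac{d\rho(y)}{|x-y|^{m-\alpha}}\Big)^{p'}dx\approx\sum_{Q\text{ dyadic}}\ell(Q)^{(\alpha p-m)(p'-1)}\rho(Q)^{p'}.$$
Apply it in each of the $d$ variables in turn, using Tonelli's theorem. This gives
$$\|\mathcal J\rho\|_{L^{p'}(dx)}^{p'}\approx\mathcal E(\rho),\tag{17}$$
first for finite $\rho$, and then for $\sigma$-finite $\rho$ by monotone convergence.

For $q\ge1$, duality shows that $\mathcal N_q(\mu)$ and $N_q(\mu)$ are the suprema of $\|\mathcal J(g\mu)\|_{p'}$ and $\mathcal E(g\mu)^{1/p'}$, respectively, over $g\ge0$ with $\|g\|_{L^{q'}(\mu)}\le1$. For $q<1$, Maurey's factorization theorem for positive operators (see [HV, Theorem 2.2]) says that they are the infima of the same quantities over $0<g<\infty$ with $\int g^{-q/(1-q)}d\mu\le1$. In both cases (17) yields
$$\mathcal N_q(\mu)\approx N_q(\mu)\qquad\text{for every }\mathcal D.\tag{18}$$

**The case $q<p$.** Every ball in $\mathbb R^m$ lies in a cube of comparable size from one of the $3^m$ standard shifted dyadic grids. Hence $\mathcal W\mu$ is pointwise comparable to the sum of the potentials $W\mu$ over finitely many product grids. Apply (18) and Theorem 1(a) to each grid.

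**The case $q=p$.** By duality, the testing quantity in Theorem 3 is at most $\mathcal N_p(\mu)$. Conversely, summing a geometric series in each variable gives
$$\mathcal J(1_R\mu)\gtrsim\sum_{Q\subset R}\mu(Q)1_Q\prod_i\ell(Q_i)^{\alpha_i-n_i}.$$
The $p'$-th power of a sum of nonnegative terms is at least the sum of their $p'$-th powers. Thus
$$\int_R\mathcal J(1_R\mu)^{p'}dx\gtrsim\sum_{Q\subset R}w(Q)\mu(Q)^{p'}.$$
Now apply Theorem 1(b) and (18).

**The case $q>p$.** Since $\alpha_ip<n_i$, we have $K(R)\approx w(R)$. Apply Theorem 1(c) and (18).

**The strong capacitary inequality.** The kernel of $\mathcal J$ is lower semicontinuous, so the general theory of [AH, §§2.3 and 2.5] gives the following facts.

* For $f\ge0$, the set $\{\mathcal Jf>t\}$ is open, and its capacity is the supremum of the capacities of its compact subsets.
* Each compact set $E$ carries a measure $\mu_E$, of mass equal to the capacity of $E$, with $\mathcal J((\mathcal J\mu_E)^{p'-1})\le1$ on its support.

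The proof of Lemma 4, with $\mathcal J\mu_E$ in place of $\rho^*$, gives $\mathcal N_p(\mu_E)\le1$. By (18), a fixed multiple of $\mu_E$ is admissible. Therefore Lemma 7 and (17) give (16) for $\mathcal J$ and arbitrary compact sets $E_k\subset\{\mathcal Jf>2^k\}$. Taking the supremum over these sets and letting $n\to\infty$ finishes the proof. ∎
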